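\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Ha}{\mathcal H}
\newcommand{\m}{\mathfrak m}
\newcommand{\M}{\mathfrak M}
\newcommand{\En}{\mathcal E}
\newcommand{\Fl}{\mathcal F}
\newcommand{\Ns}{\mathcal N}
\newcommand{\pa}{\partial}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

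\title{Brakke flows for crystalline mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For an arbitrary norm as surface tension and the natural mobility, we prove that every set of finite perimeter, in any dimension, is the initial datum of an integral Brakke flow coupled to a BV flow. The curvature is defined through the first variation by a measurable Cahn--Hoffman field, and the same field transports the surface energy. The density is at most two, and it equals one if the datum does not fatten. For this mobility, this removes both differentiability and strict convexity from a theorem of Antonini, De Rosa, Morini and Stuvard. At the price of double sheets, it also removes their non-fattening assumption, and it does so for every mobility within their class of surface tensions. The main step excludes oscillations of the normals by pressing the approximate flows against a parallel set of the limit with a vanishing force.
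\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $N\ge2$, and let $\phi$ and $\m$ be norms on $\R^N$, the surface tension and the mobility. We consider sets whose boundaries move by the law
\begin{equation}\label{law}
 v=-\m(\nu)\,\Div_\tau z,\qquad z\in\pa\phi(\nu).
\end{equation}
Here $\nu$ is the outer normal, $v$ is the normal velocity, and $\Div_\tau$ is the tangential divergence. A selection $z$ of the subdifferential $\pa\phi(\nu)$ is called a \emph{Cahn--Hoffman field}. The choice $\m=\phi$ is the \emph{natural mobility}. We are mainly interested in crystalline surface tensions, whose unit balls are polytopes and which are therefore neither differentiable nor strictly convex.

Equation \eqref{law} is formally a gradient flow of $P^\phi(E)=\int_{\pa^*E}\phi(\nu)\,d\Ha^{N-1}$. For a smooth vector field $\xi$, the right derivative of $s\mapsto P^\phi((\mathrm{Id}+s\xi)(E))$ at $s=0$ is the maximum of
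\begin{equation}\label{firstvar}
 \int_{\pa^*E}\big(\phi(\nu)\Div\xi-\nu\cdot D\xi\,z\big)\,d\Ha^{N-1}
\end{equation}
over all Cahn--Hoffman fields. Thus \eqref{law} has a distributional meaning for every norm, with $z$ as an additional unknown; compare \cite{BNP}. The purpose of this paper is to solve it in this sense.

\subsection{Level-set flows and Brakke flows}

The level-set formulation of \eqref{law} is well posed. This is due to Evans--Spruck \cite{ESI} and Chen--Giga--Goto \cite{CGG} for smooth norms, to Giga--Po\v z\'ar \cite{GP} for polyhedral ones, and to Chambolle, Morini, Novaga and Ponsiglione \cite{CMP,CMNP,CMNPbis} in general. These theories rest on comparison, and they do not provide a curvature on the moving boundary.

The formulations of Brakke \cite{Brakke} and Luckhaus--Sturzenhecker \cite{LS} do involve such a curvature. In the isotropic case, almost every level set is a unit-density Brakke flow \cite{ESIV} and a BV flow \cite{UL}; see \cite{Ton} for smooth anisotropies. Ilmanen \cite{Ilm} treated a prescribed non-fattening datum by elliptic regularization and repeated restarting. For fattening data, Hershkovits and White \cite{HW} showed that the outer flow of a smooth closed hypersurface supports an integral Brakke flow, and De Gennaro and Stuvard \cite{DGS} associated one with every flat flow when $N\le7$. These two results are isotropic.

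The closest work to ours is that of Antonini, De Rosa, Morini and Stuvard \cite{ADMS}, who consider data that are non-fattening in measure. For arbitrary norms they prove that the surface energy $\sigma$ of the flat flow obeys a balance $\pa_t\sigma+\Div(\mathbf b\sigma)=-\Lambda$, in which $\mathbf b$ is not related to any curvature \cite[Theorem 2]{ADMS}. If $\phi$ is $C^1$ and strictly convex, they identify $\mathbf b$ and obtain a unit-density Brakke flow which is also a BV flow \cite[Theorem 3]{ADMS}. We know of no such result for crystalline $\phi$ and general prescribed data in dimension $N\geq3$.

\subsection{The obstruction of oscillating normals}

Restarting gives convergence of the $\phi$-energies of the approximations. If the unit ball of $\phi$ has flat faces, this does not give convergence of their normals. For $\phi(p)=\sum|p_i|$, a fine staircase has the same energy as the slanted plane it approximates. If $\phi$ is not differentiable, the Cahn--Hoffman fields may oscillate as well. The products $\nu\otimes z$, $v\nu$ and $vz$ in the equations then need not converge to the products of the limits. Rectifiability and density estimates do not address this difficulty, since it can occur when the limit is a plane.

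\subsection{Main results}

Let $F_t$ denote the level-set flow, acting on uniformly continuous functions and on compact sets (see Section \ref{s:prelim}). An \emph{outermost flow} is a family of compact sets $\{K(t)\}_{t>0}$ such that $K(t)=F_{t-s}(K(s))$ whenever $0<s<t$. We write $K\subset\R^N\times(0,\infty)$ for its space-time track.

A \emph{cutoff} for a compact set $L$ is a compactly supported Lipschitz function $g$ with $0\le g\le1$ and $g=1$ on $L$. The \emph{outer perimeter} of $L$ is
\[
 P^+(L)=\sup_{O\supset L\text{ open}}P^+(L;O),\qquad
 P^+(L;O)=\inf\Big\{\int\phi(\nabla g)\,dx:\ g\text{ a cutoff for }L,\ \spt g\subset O\Big\}.
\]
It is at least $P^\phi(L)$. Let $L^\flat$ be the set of points of $L$ at which $L$ has Lebesgue density zero. To an outermost flow we attach the measures
\[
 \mu_t=\Ha^{N-1}\res\pa^*K(t)+2\,\Ha^{N-1}\res K(t)^\flat .
\]

\begin{theoremletter}[Outermost flows are Brakke and BV flows]\label{A}
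Let $\phi$ be any norm on $\R^N$ and let $\m=\phi$. Let $K$ be an outermost flow with $\sup_{t>0}P^+(K(t))<\infty$. Then, for a.e.\ $t$, the set $\pa^*K(t)\cup K(t)^\flat$ is rectifiable. It has a unit normal $\nu(\cdot,t)$, jointly Borel and pointing outward on $\pa^*K(t)$, and the measure $\sigma_t=\phi(\nu)\mu_t$ has mass $P^+(K(t))$. Moreover, there are $v\in L^2(\mu_t\,dt)$ and a Borel field $z\in\pa\phi(\nu)$ with the following properties.
\begin{itemize}
\item[(i)] For a.e.\ $t$ and all $\xi\in C^1_c(\R^N;\R^N)$,
\begin{equation}\label{curv}
 \int\big(\phi(\nu)\Div\xi-\nu\cdot D\xi\,z\big)\,d\mu_t=-\int\frac{v}{\m(\nu)}\,\xi\cdot\nu\,d\mu_t .
\end{equation}
\item[(ii)] For all $0<t_1<t_2$ and $\eta\in C^1_c(\R^N\times\R)$,
\begin{equation}\label{bv}
 \int_{K(t)}\eta\,dx\,\Big|_{t=t_1}^{t_2}=\int_{t_1}^{t_2}\!\!\int_{K(t)}\pa_t\eta\,dx\,dt+\int_{t_1}^{t_2}\!\!\int_{\pa^*K(t)}\eta\,v\,d\Ha^{N-1}dt .
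\end{equation}
\item[(iii)] The essential weak-$*$ right limit $\sigma_{t+}$ exists at every $t\ge0$. For all $0\le t_1<t_2$ and $0\le\eta\in C^1_c(\R^N\times\R)$,
\begin{equation}\label{brakke}
 \int\eta\,d\sigma_{t+}\,\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\phi(\nu)\,\pa_t\eta+v\,z\cdot\nabla\eta-\eta\,\frac{v^2}{\m(\nu)}\Big)d\mu_t\,dt .
\end{equation}
\end{itemize}
\end{theoremletter}

The outer perimeter does not increase along the flow. Hence Theorem \ref{A} applies to $F_t(L)$ for every compact $L$ with $P^+(L)<\infty$, whether or not fattening occurs. Density two cannot be excluded in this generality, as $L$ may be the boundary of a Wulff shape.

\begin{theoremletter}[Existence and unit density]\label{B}
Let $\phi$ be any norm and let $\m=\phi$. For every $E_0\subset\R^N$ of finite measure and finite perimeter there is a flow $K$ as in Theorem \ref{A} such that
\[
 \lim_{t\downarrow0}|K(t)\Delta E_0|=0,\qquad \sigma_{0+}=\phi(\nu_{E_0})\,\Ha^{N-1}\res\pa^*E_0 .
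\]
If $U_0$ is uniformly continuous, $\{U_0<0\}\subset E_0\subset\{U_0\le0\}$ and $U(\cdot,t)=F_tU_0$, then
\begin{equation}\label{sandwich}
 \{U<0\}\subset K\subset\{U\le0\}\qquad\text{in }\R^N\times(0,\infty).
\end{equation}
Suppose in addition that, for one such $U_0$,
\begin{equation}\label{nonfat}
 \overline{\{U<0\}}=\{U\le0\}\qquad\text{in }\R^N\times(0,\infty).
\end{equation}
Then $\mu_t=\Ha^{N-1}\res\pa^*K(t)$ for a.e.\ $t$, and $\sigma_{t+}=\phi(\nu_{K(t)})\Ha^{N-1}\res\pa^*K(t)$ for every $t>0$.
\end{theoremletter}

A set of finite perimeter and infinite measure has a complement of finite measure, to which the theorem applies. Condition \eqref{nonfat}, for $E_0$ and for its complement, is part of the non-fattening assumption of \cite{ADMS}. Under that assumption, Theorem \ref{B} says that the flat flow is a unit-density Brakke flow and a BV flow for \emph{every} norm. By \eqref{brakke}, the energy balance then holds with $\mathbf b=vz/\phi(\nu)$.

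\begin{theoremletter}[General mobility]\label{C}
Theorems \ref{A} and \ref{B} hold for every norm $\m$ if $\phi$ is strictly convex and of class $C^1$ away from the origin. If $\phi$ is only strictly convex, they hold for every $\m$, except that \eqref{brakke} is asserted only for test functions with $\nabla\eta=0$ on $K$.
\end{theoremletter}

For differentiable $\phi$, identity \eqref{curv} says that the generalized anisotropic mean curvature vector equals $v\nu/\m(\nu)$. So Theorem \ref{C} recovers the Brakke and BV properties proved in \cite{ADMS}, and extends them to fattening data with density at most two.

Two questions are left open. We do not treat general mobilities when $\phi$ is not strictly convex. We also do not know whether the double sheets in Theorem \ref{B} can be avoided for fattening data; compare the conjecture on outer flows in \cite{HW}.

\subsection{Pressing the flow against a parallel set}

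We approximate $\chi_K$ by smooth graphs, as in \cite{ESI}, and we restart on short time intervals, as in \cite{Ilm,ADMS}. From \cite{ADMS} we also take the idea of identifying the energy before the curvature. Two further ingredients are needed.

The first is a clearing-out estimate in the spirit of \cite{Brakke}, valid for all norms (Lemma \ref{l:point}). It follows from comparison with a forced flow, and it does not use the Michael--Simon inequalities now known for $C^1$ anisotropies \cite{FT,DGPR}. Combined with the rectifiability criterion of \cite{ADHR}, which extends \cite{DDG}, it shows that $K$ is flat in the Kuratowski sense at almost every point of the interface. Near such points, the Euclidean parallel sets of $K$ in space-time have no staircases.

The second ingredient transfers this property to approximate solutions. A parallel set is a subsolution. We use it as an obstacle and push a flow onto it with a constant force $\alpha$. A Duhamel formula (Lemma \ref{l:duhamel}) bounds the total force spent by the volume between the forced and the free flow, plus $\alpha$ times the energy lost. For an outermost flow this volume can be made much smaller than $\alpha$. The forced flow therefore lies on the obstacle, apart from a portion of small energy, even as $\alpha\to0$. Its normals and velocities converge strongly, and only $z$ has to be averaged.

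\medskip
\noindent\textbf{Organization of the paper.} Section \ref{s:prelim} collects known facts, and Section \ref{s:graph} contains the estimates for graphs. Section \ref{s:structure} describes the fine structure of outermost flows. Theorems \ref{A}, \ref{B} and \ref{C} are proved in Sections \ref{s:A}, \ref{s:B} and \ref{s:C}. The Appendix bounds the outer perimeter.

\section{Notation and preliminaries}\label{s:prelim}

The mobility is arbitrary unless we say otherwise. Constants $C$ depend only on $N,\phi,\m$. Points of space-time are written $X=(x,t)$ or $Y$, and $\R^N$ is identified with $\R^N\times\{0\}$. The operators $\nabla$, $D$ and $\Div$ act on $x$ unless otherwise indicated. We set $(p\otimes\zeta)x=(\zeta\cdot x)p$ and take the divergence of a matrix row by row. The polar norm of $\phi$ is $\phi^o$, so that $\pa\phi(p)=\{\zeta:\phi^o(\zeta)\le1,\ \zeta\cdot p=\phi(p)\}$. The set of points of Lebesgue density $\theta$ of $E$ is $E^{(\theta)}$. For sets of finite perimeter we follow \cite{Maggi}.

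\subsection{The level-set flow}

We use the following properties of the flow constructed in \cite{CMP,CMNP,CMNPbis}.
\begin{itemize}
\item[(L1)] $F_t$ is an order-preserving semigroup on uniformly continuous functions, and $(x,t)\mapsto F_tg(x)$ is continuous. If $\theta$ is monotone and uniformly continuous, then $F_t(\theta\circ g)=\theta\circ F_tg$.
\item[(L2)] If smooth uniformly convex norms $(\phi_j,\m_j)$ converge to $(\phi,\m)$, then the viscosity solutions of $\pa_tu=\m_j(\nabla u)\Div\nabla\phi_j(\nabla u)$ with datum $g$ converge locally uniformly to $F_tg$.
\end{itemize}
Half-spaces are stationary, so $\spt F_tg$ lies in the closed convex hull of $\spt g$. For compact $L$ one sets $F_t(L)=\{F_tg_L=1\}$, where $g_L=(1-\dist(\cdot,L))^+$. Comparing a cutoff with functions of the form $\theta\circ g_L$ gives:
\begin{itemize}
\item[(L3)] If $g$ is a cutoff for $L$, then $F_tg=1$ on $F_t(L)$. Let $O$ be a neighborhood of the compact set $\{(x,t):0\le t\le T,\ x\in F_t(L)\}$. If $\spt g$ is close enough to $L$, then $F_tg(x)=0$ for all $(x,t)\notin O$ with $t\le T$.
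\end{itemize}

\subsection{Outer perimeter}

By truncation and mollification, $P^+(L;O)$ is unchanged if one uses only smooth cutoffs equal to $1$ near $L$. Suppose that Lipschitz functions $w_k$ on an open set $Q\supset L$ tend to $1$ uniformly on $L$, and to $0$ uniformly outside each neighborhood of $L$. Truncation then gives
\begin{equation}\label{lsc}
 P^+(L)\le\liminf_k\int_Q\phi(\nabla w_k)\,dx .
\end{equation}
The next lemma is proved in the Appendix. It is an anisotropic version, with a sharp constant, of a one-sided approximation result of Gui, Hu and Li \cite{GHL}.

\begin{lemma}\label{l:outer}
If $L$ is compact with finite perimeter and $L^\flat$ is rectifiable with finite $\Ha^{N-1}$ measure, then $P^+(L)\le P^\phi(L)+2\int_{L^\flat}\phi(\nu)\,d\Ha^{N-1}$.
\end{lemma}

\subsection{Rectifiability}

Let $\Theta^*(\omega,\cdot)$ be the upper $N$-dimensional density of a measure $\omega$ on $\R^{N+1}$.

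\begin{theorem}[{\cite[Proposition 3.1]{ADHR}}]\label{t:adhr}
Let $\mathbf M$ be a Radon measure on an open subset of $\R^{N+1}$ with values in the $(N+1)\times(N+1)$ matrices. Assume that its space-time divergence is a Radon measure and that $d\mathbf M/d|\mathbf M|$ has rank at least $N$ a.e. Then $|\mathbf M|\ll\Ha^N$, and the restriction of $|\mathbf M|$ to $\{\Theta^*(|\mathbf M|,\cdot)>0\}$ is concentrated on a countably $N$-rectifiable set.
\end{theorem}

At $\Ha^N$-a.e.\ point of this set the blow-up of $\mathbf M$ is divergence free, because $|\Div\mathbf M|$ has finite upper density there. Hence, if $n$ is the normal to the set,
\begin{equation}\label{tangent}
 \frac{d\mathbf M}{d|\mathbf M|}\,n=0 .
\end{equation}
The rank condition will come from the following fact.

\begin{lemma}\label{l:rank}
If $R$ lies in the convex hull of $\{q\otimes\zeta:\phi(q)\le1,\ \phi^o(\zeta)\le1\}$, then $\dim\ker(I-R)\le1$.
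\end{lemma}

\begin{proof}
Suppose that $R$ is the identity on a two-dimensional subspace. By the Kadec--Snobar theorem \cite{KS}, there is a projection $\Pi$ onto this subspace with $\phi(\Pi q)\le\sqrt2\,\phi(q)$ for all $q$. Since $\tr((q\otimes\zeta)\Pi)=\zeta\cdot\Pi q$, we get $2=\tr\Pi=\tr(R\Pi)\le\sqrt2$, which is absurd.
\end{proof}

\section{The graphical approximation}\label{s:graph}

\subsection{The equation and its basic identities}

Let $Q$ be an open cube centered at the origin, with $|Q|\ge1$. Functions compactly supported in $Q$ are extended periodically. For $\gamma\in(0,1]$, a \emph{$\gamma$-regularization} is a pair
\[
 \Phi(p)=\tilde\phi(p,\varepsilon),\qquad \M(p)=\tilde\m(p,\varepsilon),\qquad 0<\varepsilon\le\gamma/(2|Q|).
\]
Here $\tilde\phi,\tilde\m$ are smooth uniformly convex norms on $\R^{N+1}$ whose ratios to $\phi(p)+|s|$ and $\m(p)+|s|$, respectively, lie in $[1,1+\gamma]$. When $\m=\phi$ we always take $\M=\Phi$. We have $D^2\Phi>0$, $C^{-1}\Phi\le\M\le C\Phi$, and
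\begin{equation}\label{reg}
 \phi\le\Phi\le(1+\gamma)\phi+\frac{\gamma}{|Q|},\qquad \phi^o(\nabla\Phi)\le1+\gamma,\qquad |\Phi(p)-p\cdot\nabla\Phi(p)|\le\frac\gamma{|Q|}.
\end{equation}
The first pair of inequalities also holds for $\m$ and $\M$.

We study periodic solutions of the equation with force $f$,
\begin{equation}\label{pde}
 \pa_tu=\M V,\qquad V=H+f,\qquad H=\Div Z,\qquad Z=\nabla\Phi(\nabla u).
\end{equation}
Here and below $\Phi$ and $\M$ are evaluated at the gradient of the solution. The energy is $\En(u)=\int_Q\Phi\,dx$.

Let $f=f(t)$ be piecewise constant. The maximum principle then preserves the Lipschitz constant, so smooth data have global solutions, smooth between the jumps of $f$ \cite{LSU}. These obey the comparison principle. For $f=0$ we denote the solution operator by $G_t$. It commutes with the addition of constants, and so it extends to continuous data as a contraction in the supremum norm.

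\begin{lemma}\label{l:approx}
Given $\gamma$, $T$ and finitely many $g\in C_c^\infty(Q)$, there is a $\gamma$-regularization such that $|G_tg-F_tg|\le\gamma$ on $Q\times[0,T]$ for each of them.
\end{lemma}

\begin{proof}
By (L2), we can choose $\tilde\phi,\tilde\m$ so that the viscosity solutions for the norms $\tilde\phi(\cdot,0),\tilde\m(\cdot,0)$ are within $\gamma/2$ of $F_tg$. Their supports stay in a compact subset of $Q$, so their periodic extensions are again viscosity solutions. As $\varepsilon\to0$, the coefficients $\M D^2\Phi$ stay bounded and converge locally uniformly away from $p=0$. By stability and comparison for viscosity solutions \cite{CGG,ESI,Giga}, $G_tg$ converges uniformly to these extensions.
\end{proof}

Differentiation shows that smooth solutions of \eqref{pde} satisfy
\begin{equation}\label{ids}
 \Div(\Phi I-\nabla u\otimes Z)=-H\nabla u,\qquad \pa_t\Phi-\Div(\M VZ)=-\M VH .
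\end{equation}
Let $|f|\le\beta$ and $\eta=e^{-\beta|x-x_0|}$. The second identity and Young's inequality give
\begin{equation}\label{weighted}
 \frac{d}{dt}\int_{\R^N}\eta\,\Phi+\frac12\int_{\R^N}\eta\,\M V^2\le C\beta^2\int_{\R^N}\eta\,\Phi .
\end{equation}
The same holds with $\eta=1$ and integrals over $Q$.

\begin{definition}\label{d:alpha}
An \emph{$\alpha$-solution} on $[t_1,t_2]$ is a continuous periodic function $b$, uniformly Lipschitz in $x$, with $\pa_tb=:\M V\in L^2$, which satisfies
\begin{gather}
 \En(b(t))+\frac12\int_{t_1}^t\!\int_Q\M V^2\le e^{C\alpha^2(t-t_1)}\En(b(t_1))\qquad(t_1\le t\le t_2),\label{w1}\\
 \Big|\int_{t_1}^{t_2}\!\!\int_Q\big(\Phi\Div\xi-\nabla b\cdot D\xi\,Z-V\,\xi\cdot\nabla b\big)\Big|\le C\alpha\int_{t_1}^{t_2}\!\!\int_Q|\xi|\,\Phi,\label{w2}\\
 \int_Q\eta\,\Phi\,\Big|_{t=t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int_Q\Big(\Phi\,\pa_t\eta-\M\big(VZ\cdot\nabla\eta+\eta V^2-\alpha\eta|V|\big)\Big)\label{w3}
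\end{gather}
for all periodic $\xi$ and $\eta\ge0$ of class $C^1$.
\end{definition}

By \eqref{ids} and \eqref{weighted}, smooth solutions with $|f|\le\alpha$ are $\alpha$-solutions.

\subsection{A clearing-out estimate}

Let $u$ and $w$ solve \eqref{pde} with forces $f(t)$ and $f(t)+c$, where $c>0$, and let $w(s)=u(s)$. If $\m^o(e)\le c$, then $u(x-(t-s)e,t)$ is a subsolution of the equation for $w$. Therefore
\begin{equation}\label{spread}
 w(x+y,t)\ge u(x,t)\qquad\text{whenever }\m^o(y)\le c\,(t-s).
\end{equation}

\begin{lemma}\label{l:point}
Let $\rho\in(0,1]$, and let $u\ge0$ solve \eqref{pde} on $[s,s+\rho^2]$ with a piecewise constant force $f(t)\in[0,1]$. Then, for every $x_0$,
\[
 u(x_0,s+\rho^2)\le C\rho^{-N}\int_{\R^N}e^{-|x-x_0|/\rho}\,(u+\rho\,\Phi)(x,s)\,dx .
\]
\end{lemma}

\begin{proof}
Take $w$ as above with $c=1/\rho$, and let $\eta=e^{-|x-x_0|/\rho}$. The force is at most $2/\rho$. The computation giving \eqref{weighted} and Gronwall's lemma bound both $\sup_t\int\eta\,\Phi(\nabla w)$ and $\iint\eta\,(\pa_tw)^2/\M$ by $C\int\eta\,\Phi(\nabla u(s))$. By the Cauchy--Schwarz inequality,
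\[
 \int\eta\,w(s+\rho^2)\le\int\eta\,u(s)+C\rho\int\eta\,\Phi(\nabla u(s)).
\]
Since $w\ge0$, \eqref{spread} shows that the left side is at least $C^{-1}\rho^Nu(x_0,s+\rho^2)$.
\end{proof}

\subsection{The cost of a one-sided force}

In this subsection $\m=\phi$ and $\M=\Phi$. The next lemma is where the natural mobility is needed. Its point is that no derivative of $f$ appears in the estimate.

\begin{lemma}\label{l:duhamel}
Let $b$ be a smooth solution of \eqref{pde} on $[t_1,t_2]$ with $-\alpha\le f(x,t)\le0$. Set $c_s=G_{t_2-s}b(s)$. Then $b(t_2)\le c_s\le c_{t_1}$, and
\[
 \int_{t_1}^{t_2}\!\!\int_Q|f|\,\Phi(\nabla b)\le\int_Q\big(c_{t_1}-b(t_2)\big)+\alpha\int_{t_1}^{t_2}\big(\En(b(s))-\En(c_s)\big)\,ds .
\]
\end{lemma}

\begin{proof}
Fix $s$. For $t\ge s$ let $u(t)=G_{t-s}b(s)$, and evaluate $\Phi,Z,H$ and $A=D^2\Phi$ along $u$. The function $y(t)=-\pa_s[G_{t-s}b(s)]$ solves the linearized equation
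\[
 \pa_ty=\mathcal Ly:=\Phi\Div(A\nabla y)+HZ\cdot\nabla y,\qquad y(s)=|f(s)|\,\Phi .
\]
The spatial gradient of $\Phi=\Phi(\nabla u)$ is $D^2u\,Z$, and $A\,D^2u\,Z=(Z\cdot\nabla)Z$. The divergence of this field is $Z\cdot\nabla H+\tr((DZ)^2)$. Since $\pa_t\Phi=Z\cdot\nabla(\Phi H)$, it follows that
\[
 \pa_t\Phi=\mathcal L\Phi-\Phi\,\tr((DZ)^2),\qquad \tr((DZ)^2)=|A^{1/2}D^2u\,A^{1/2}|^2\ge0 .
\]
Hence $w=y/\Phi$ solves
\[
 \Phi\,\pa_tw=\Div(\Phi^2A\nabla w)+\Phi HZ\cdot\nabla w+\Phi\,\tr((DZ)^2)\,w,\qquad w(s)=|f(s)| .
\]
Let $\tilde w$ solve the same problem without the last term. The maximum principle gives $0\le\tilde w\le\alpha$ and $\tilde w\le w$. By the second identity in \eqref{ids} the transport terms cancel, and
\[
 \frac d{dt}\int_Q\Phi\,\tilde w=-\int_Q\Phi H^2\tilde w\ge-\alpha\int_Q\Phi H^2=\alpha\frac d{dt}\En(u(t)).
\]
Thus $-\pa_sc_s=y(t_2)\ge0$, and
\[
 -\frac d{ds}\int_Qc_s\ge\int_Q|f(s)|\,\Phi(\nabla b(s))-\alpha\big(\En(b(s))-\En(c_s)\big).
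\]
Integration in $s$ proves the lemma, because $c_{t_2}=b(t_2)$.
\end{proof}

\begin{proposition}[Flow above a sup-convolution]\label{p:obstacle}
Let $u$ be a smooth solution of \eqref{pde} with $f=0$ on $[t_1-r,t_2+r]$. On $\R^N\times[t_1,t_2]$ set
\[
 a(X)=\max\{u(X+Y):\ Y\in\R^{N+1},\ |Y|\le r\}.
\]
Let $b_1\ge a(t_1)$ be smooth and periodic, and let $\alpha>0$. Then there is an $\alpha$-solution $b$ with $b(t_1)=b_1$ and $a(t)\le b(t)\le G_{t-t_1}b_1$, such that
\begin{equation}\label{contact}
 \iint_{\{b>a\}}\Phi\,dx\,dt\le\frac1\alpha\int_Q\big(G_{t_2-t_1}b_1-a(t_2)\big)+(t_2-t_1)\big(e^{C\alpha^2(t_2-t_1)}\En(b_1)-\En_*\big).
\end{equation}
Here the first integral is over one period, and $\En_*=\inf\{\En(c):\ c\text{ smooth},\ a(t_2)\le c\le G_{t_2-t_1}b_1\}$.
\end{proposition}

\begin{proof}
Let $\theta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\delta>0$ choose a smooth periodic $a^\delta$ with $a\le a^\delta\le a+\delta$ and $|\nabla a^\delta|\le\Lip a$. Let $b^\delta$ solve \eqref{pde} with datum $b_1$ and force
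\[
 f^\delta=-\alpha\,\theta\big((b^\delta-a^\delta)/\delta\big).
\]
At a spatial maximum of $|\nabla b^\delta|$, the differentiated equation gives
\[
 \tfrac12\pa_t|\nabla b^\delta|^2\le-\alpha\delta^{-1}\theta'\,\Phi\,(\nabla b^\delta-\nabla a^\delta)\cdot\nabla b^\delta .
\]
So $|\nabla b^\delta|\le\max\{\Lip b_1,\Lip a\}$, and $b^\delta$ exists and is smooth on all of $[t_1,t_2]$. Each translate $u(\cdot+Y)$ with $|Y|\le r$ lies below $a^\delta$, and so solves the same penalized equation. Comparison gives $a\le b^\delta\le G_{t-t_1}b_1$. By Lemma \ref{l:duhamel} and \eqref{w1}, the quantity $\alpha^{-1}\iint|f^\delta|\,\Phi(\nabla b^\delta)$ is bounded by the right side of \eqref{contact}.

By \eqref{w1}, $\pa_tb^\delta$ and $H^\delta$ are bounded in $L^2$. Along a sequence $\delta\to0$, the functions $b^\delta$ therefore converge uniformly to some $b$. Moreover
\[
 \iint(Z^\delta-Z^{\delta'})\cdot\nabla(b^\delta-b^{\delta'})=-\iint(H^\delta-H^{\delta'})(b^\delta-b^{\delta'})\longrightarrow0 .
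\]
As $\Phi$ is uniformly convex on bounded sets, $\nabla b^\delta\to\nabla b$ in $L^2$. Together with the weak convergence of $\pa_tb^\delta$ and lower semicontinuity, this lets us pass to the limit in \eqref{w1}--\eqref{w3}. Finally $|f^\delta|\to\alpha$ pointwise on $\{b>a\}$, and Fatou's lemma gives \eqref{contact}.
\end{proof}

\section{The fine structure of outermost flows}\label{s:structure}

\subsection{Outer approximations}

Let $K$ be an outermost flow and set $p(t)=P^+(K(t))$. Let $0<t_1<t_2$ with $p(t_1)<\infty$, and let $Q\supset K(t_1)$.

\begin{definition}\label{d:outer}
An \emph{outer approximation} on $[t_1,t_2]$ is a sequence of $\alpha_k$-solutions $b_k$ for $\gamma_k$-regularizations, with $\alpha_k,\gamma_k\to0$, such that:
\begin{itemize}
\item[(a)] in $\overline Q\times[t_1,t_2]$, $b_k\to1$ uniformly on $K$, and $b_k\to0$ uniformly on compact sets disjoint from $K$;
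\item[(b)] $\limsup_k\En(b_k(t_1))\le p(t_1)$.
\end{itemize}
It is \emph{free} if the $b_k$ are smooth nonnegative solutions of \eqref{pde} with $f=0$.
\end{definition}

Free outer approximations exist. Indeed, take almost optimal smooth cutoffs $g_k$ for $K(t_1)$ whose supports shrink to $K(t_1)$, and apply (L3) and Lemma \ref{l:approx} to $G_{t-t_1}g_k$. From \eqref{lsc} and \eqref{w1} we deduce
\begin{equation}\label{mono}
 p(t_2)\le p(t_1),\qquad |K(t_2)\Delta K(t_1)|\le Cp(t_1)\sqrt{t_2-t_1},
\end{equation}
and that $K$ has finite perimeter in $\R^N\times(t_1,t_2)$. The same argument gives $P^+(F_t(L))\le P^+(L)$ for every compact $L$.

For the rest of this section we assume that $P_0:=\sup_{t>0}p(t)<\infty$.

\subsection{Flatness}

We define two sets of points $Y\in K$ at which $(K-Y)/r$ has a Kuratowski limit $K_Y$ as $r\to0$. In both cases $n$ is a unit vector whose spatial part is nonzero.
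\begin{itemize}
\item $Y\in\Fl_1$ if $Y\in\pa^*K$ with outer normal $n$, and $K_Y=\{X\cdot n\le0\}$.
\item $Y\in\Fl_2$ if $K_Y=n^\perp$.
\end{itemize}
On $\Fl=\Fl_1\cup\Fl_2$ we define $\nu$ and $v$ by $n=(\nu,-v)/\sqrt{1+v^2}$, with a Borel choice of the sign of $n$ on $\Fl_2$.

\begin{proposition}\label{p:flat}
The set $\Fl$ is countably $N$-rectifiable and contains $\Ha^N$-almost all of $K\setminus K^{(1)}$.
\end{proposition}

\begin{proof}
It suffices to argue in a slab $\R^N\times(t_1,t_2)$. Let $u_k$ be a free outer approximation, and extend $K$ periodically.

\smallskip\noindent\textit{Step 1: A rectifiable measure.}
Along a subsequence we have weak-$*$ limits of measures
\[
 \Phi\rightharpoonup\lambda,\qquad \Phi(1+|H|)\rightharpoonup\omega,\qquad \nabla u_k\otimes Z\rightharpoonup R\lambda,\qquad -\M HZ\rightharpoonup\mathbf b\lambda .
\]
Here $\lambda\le\omega\ll\lambda$, by \eqref{w1} and the Cauchy--Schwarz inequality. Also $|D_{x,t}\chi_K|\le C\omega$. By \eqref{ids} and \eqref{w1}, the space-time divergence of
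\begin{equation}\label{M}
 \mathbf M=\begin{pmatrix}I-R&0\\ \mathbf b^{\top}&1\end{pmatrix}\lambda
\end{equation}
is a measure. By \eqref{reg} and Lemma \ref{l:rank}, its polar has rank at least $N$.

Let $\Sigma=\{\Theta^*(\omega,\cdot)>0\}$. The measures $\omega$ and $|\mathbf M|$ are mutually absolutely continuous, so their sets of positive upper density agree up to an $\omega$-null set. Since $\Ha^N\res\Sigma\ll\omega$, Theorem \ref{t:adhr} shows that $\Sigma$ is countably $N$-rectifiable. Consequently, at $\Ha^N$-a.e.\ $Y\in\Sigma\cap K$, the blow-ups of both $\omega$ and $\omega\res K$ converge to $\vartheta\Ha^N\res n^\perp$, for some $\vartheta\in(0,\infty)$ and some unit vector $n$. By \eqref{tangent} we have $(\mathbf b,1)\cdot n=0$, so the spatial part of $n$ is nonzero. At a.e.\ point of $\pa^*K\subset\Sigma$ we may take $n$ to be the outer normal.

\smallskip\noindent\textit{Step 2: A lower bound on $K$.}
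Let $X_0=(x_0,t_0)\in K$ lie in the slab and let $\rho<\frac12\min\{1,t_0-t_1\}$. We claim that
\begin{equation}\label{lower}
 C^{-1}\le\rho^{-N-1}\int_Ke^{-|X-X_0|/\rho}\,dX+\rho^{-N}\int e^{-|X-X_0|/\rho}\,d\omega .
\end{equation}
Set $\eta=e^{-|x-x_0|/\rho}$ and $J_k(t)=\rho^{-N}\int\eta\,(u_k+\rho\Phi)\,dx$. By \eqref{ids}, $J_k'\le C\rho^{-N}\int\eta\,\Phi|H|$. Lemma \ref{l:point} then gives
\[
 u_k(X_0)\le CJ_k(t_0-\rho^2)\le\frac C\rho\int_{t_0-\rho}^{t_0-\rho/2}J_k\,dt+C\rho^{-N}\int_{t_0-\rho}^{t_0}\int\eta\,\Phi|H| .
\]
For these times $\eta\le e\cdot e^{-|X-X_0|/\rho}$. Letting $k\to\infty$ proves \eqref{lower}.

\smallskip\noindent\textit{Step 3: Conclusion.}
At a point of $K^{(0)}\setminus\Sigma$ the right side of \eqref{lower} tends to zero with $\rho$. Hence $\Fl_2\subset K\cap K^{(0)}\subset\Sigma$, and $\Fl$ is countably rectifiable. By Federer's theorem, a.e.\ $Y\in K\setminus K^{(1)}$ lies in $\pa^*K$ or in $K^{(0)}$, and has the blow-up properties of Step 1. Set $K_Y=\{X\cdot n\le0\}$ in the first case and $K_Y=n^\perp$ in the second.

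Every point of $K_Y$ is a limit of points of $(K-Y)/r$. This follows from the blow-up of $\chi_K$ in the first case, and from that of $\omega\res K$ in the second. Conversely, suppose that $X_j\in K$, $r_j\to0$ and $(X_j-Y)/r_j\to\bar X\notin K_Y$. We apply \eqref{lower} at $X_j$ with $\rho=\tau r_j$. The ratio $\omega(B_s(Y))/s^N$ is bounded for $s\in(0,\infty)$, so we can let $j\to\infty$ and obtain
\[
 C^{-1}\le\tau^{-N-1}\int_{K_Y}e^{-|X-\bar X|/\tau}\,dX+\vartheta\,\tau^{-N}\int_{n^\perp}e^{-|X-\bar X|/\tau}\,d\Ha^N .
\]
The right side tends to zero with $\tau$, a contradiction. Thus $Y\in\Fl$.
\end{proof}

\begin{corollary}\label{c:slices}
For a.e.\ $t$, the slice $\Fl(t)$ is countably rectifiable with normal $\nu$, and up to $\Ha^{N-1}$-null sets
\[
 \Fl_1(t)=\pa^*K(t),\qquad \Fl_2(t)=K(t)^\flat ,
\]
with $\nu$ the outer normal on the first set. Moreover \eqref{bv} holds.
\end{corollary}

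\begin{proof}
The rectifiability follows from the coarea formula, and the claims on $\Fl_1(t)$ from \cite[Theorem 18.11]{Maggi}. Clearly $\Fl_2(t)\subset K(t)^\flat$.

At $\Ha^N$-a.e.\ $Y=(y,t)\in K^{(1)}$ we have $|D_{x,t}\chi_K|(B_r(Y))=o(r^N)$. By the continuity in \eqref{mono}, for $|t'-t|<r$,
\[
 |B_r(y)\setminus K(t)|\le|B_r(y)\setminus K(t')|+|D_{x,t}\chi_K|(B_{2r}(Y)).
\]
Averaging in $t'$ shows that $y\in K(t)^{(1)}$. Almost all slices of an $\Ha^N$-null set are $\Ha^{N-1}$-null. So Proposition \ref{p:flat} gives $K(t)^\flat\subset\Fl_2(t)$ up to a null set, for a.e.\ $t$.

Finally $D_{x,t}\chi_K=-n\,\Ha^N\res\Fl_1$. By the coarea formula, $\pa_t\chi_K=v\,\Ha^{N-1}\res\pa^*K(t)\,dt$. With \eqref{mono}, this is \eqref{bv}.
\end{proof}

We call \emph{regular} the times for which the statements on slices in Corollary \ref{c:slices} hold.

\subsection{Transversal segments and the energy}

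Let $\Ns$ be the disjoint union of one copy of $\Fl_1$ and two copies of $\Fl_2$. On the second copy of $\Fl_2$ we reverse the signs of $n$, $\nu$ and $v$. A point of $\Ns$ is thus a flat point together with a side on which the complement of $K$ lies. Let $\hat\sigma_t$ be the measure on $\Ns$ given by $\phi(\nu)\Ha^{N-1}$ on the time-$t$ slice of each copy. For regular $t$ it projects to $\sigma_t$.

\begin{lemma}\label{l:tubes}
Let $\pi$ be a finite Borel measure on $\Ns$ and let $\delta\in(0,1)$. There are finitely many disjoint compact sets $\Ns_i\subset\Ns$ with $\pi(\Ns\setminus\bigcup_i\Ns_i)<\delta$, vectors $\zeta_i\in\R^N$ with $\phi^o(\zeta_i)=1$, and numbers $c,\rho>0$, such that:
\begin{itemize}
\item[(i)] on $\Ns_i$, the functions $\nu,v$ are continuous, the convergence $(K-Y)/r\to K_Y$ is uniform, and $\zeta_i\cdot\nu\ge(1-\delta)\phi(\nu)$;
\item[(ii)] $\dist(Y+s\zeta_i,K)\ge cs$ for $Y\in\Ns_i$ and $0<s\le\rho$;
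\item[(iii)] the segments $Y+(0,\rho]\zeta_i$, for all $i$ and $Y\in\Ns_i$, are pairwise disjoint.
\end{itemize}
\end{lemma}

\begin{proof}
By the theorems of Lusin and Egorov, we find disjoint compact subsets of $\Fl_1$ or of $\Fl_2$ on which $\nu,v$ are continuous, $\nu$ has small oscillation, and the convergence is uniform. We arrange that their copies in $\Ns$ miss measure less than $\delta$, and we call these copies $\Ns_i$. Choose $\zeta_i\in\pa\phi(\nu(Y))$ for one $Y\in\Ns_i$, taking opposite vectors on two copies of the same set. This gives (i).

As $s\downarrow0$, $\dist(Y+s\zeta_i,K)/s\to\zeta_i\cdot n(Y)>0$ uniformly on $\Ns_i$, which gives (ii). Segments over different compact sets are disjoint when $\rho$ is small. Segments over the same compact set are parallel. If two of them meet, then $Y+s\zeta_i\in K$ for some $Y\in\Ns_i$ and $0<s\le2\rho$. After halving $\rho$, this contradicts (ii).
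\end{proof}

Let $T_i$ be the union of the segments over $\Ns_i$. By the area formula, for regular $t$ and Borel $h\ge0$,
\begin{equation}\label{area}
 \int_{T_i(t)}h\,dx\ge(1-\delta)\int_{\Ns_i}\int_0^\rho h(Y+s\zeta_i)\,ds\,d\hat\sigma_t(Y).
\end{equation}

\begin{proposition}\label{p:energy}
If $t$ is regular, then $\sigma_t(\R^N)=p(t)$. If $b_k$ is an outer approximation on an interval containing $t$ and $\eta\ge0$ is continuous, then
\begin{equation}\label{locallsc}
 \liminf_k\int_Q\eta\,\phi(\nabla b_k(t))\,dx\ge\int\eta\,d\sigma_t .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{l:tubes} to any finite measure $\pi\le\hat\sigma_t$. The values of $b_k$ at the two ends of the segments tend uniformly to $1$ and $0$, and $\phi(\nabla b_k)\ge|\zeta_i\cdot\nabla b_k|$. By \eqref{area}, the left side of \eqref{locallsc} is at least
\[
 (1-\delta)\sum_i\int_{\Ns_i}\min_{0\le s\le\rho}\eta(Y+s\zeta_i)\,d\pi(Y).
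\]
Letting $\rho\to0$, then $\delta\to0$, and then $\pi\uparrow\hat\sigma_t$, we get \eqref{locallsc}. Taking $\eta=1$ and an approximation that starts at $t$ gives $\sigma_t(\R^N)\le p(t)$. The reverse inequality is Lemma \ref{l:outer}.
\end{proof}

\section{Natural mobility: convergence of normals and proof of Theorem \ref{A}}\label{s:A}

We keep the notation and the assumptions of Section \ref{s:structure}. Set
\[
 \mathcal C=\{(q,\zeta):\ \phi(q)=1,\ \zeta\in\pa\phi(q)\}.
\]

\subsection{The limit measure on one interval}

Let $t_1<t_2$ be regular times and let $b_k$ be an outer approximation on $[t_1,t_2]$. Let $\Gamma_k$ be the image of the measure $\Phi\,dx\,dt$ on $Q\times(t_1,t_2)$ under the map
\[
 X\longmapsto(X,q,\zeta,V)=\Big(X,\ -\frac{\nabla b_k}{\Phi},\ -Z,\ \frac{\pa_tb_k}{\M}\Big).
\]
By \eqref{w1}, the integrals $\int(1+V^2)\,d\Gamma_k$ are bounded. So a subsequence converges narrowly to a measure $\Gamma$, and continuous integrands with linear growth in $V$ pass to the limit. The next lemma holds for every mobility.

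\begin{lemma}\label{l:gamma}
The measure $\Gamma$ is concentrated on $\{(q,\zeta)\in\mathcal C\}$ and has mass at most $(t_2-t_1)p(t_1)$. For $\xi$ and $\eta\ge0$ of class $C^1$ with spatial support in $Q$, and also for $\eta\equiv1$,
\begin{gather}
 \int\big(\Div\xi-q\cdot D\xi\,\zeta+V\,\xi\cdot q\big)\,d\Gamma=0,\label{g1}\\
 \int\eta\,d\sigma_t\,\Big|_{t=t_1}^{t_2}\le\int\Big(\pa_t\eta+\m(q)\big(V\zeta\cdot\nabla\eta-\eta V^2\big)\Big)\,d\Gamma .\label{g2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{reg}, we have $\phi(q)\le1$ and $\phi^o(\zeta)\le1+\gamma_k$ on $\spt\Gamma_k$, and $\int|1-q\cdot\zeta|\,d\Gamma_k\to0$. This gives the first claim. The mass bound follows from \eqref{w1}, and \eqref{g1} follows from \eqref{w2}.

In \eqref{w3} we may replace $\M$ by $\m(\nabla b_k)=\m(q)\Phi$. In the quadratic term this only increases the right side. In the linear terms the error vanishes, by the Cauchy--Schwarz inequality and because $\iint(\M-\m(\nabla b_k))\to0$. The quadratic term is then treated by lower semicontinuity. On the left side we use \eqref{locallsc} at $t_2$. At $t_1$, Proposition \ref{p:energy} and Definition \ref{d:outer}(b) show that $\Phi\,dx$ converges narrowly to $\sigma_{t_1}$. This proves \eqref{g2}.
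\end{proof}

\subsection{Approximations without oscillations}

\begin{proposition}\label{p:key}
Let $\m=\phi$, let $t_1<t_2$ be regular, and let $Q\supset K(t_1/2)$. Set
\[
 \Delta=(t_2-t_1)\big(p(t_1)-p(t_2)\big).
\]
There is an outer approximation on $[t_1,t_2]$ whose limit $\Gamma$ satisfies, for all continuous $\Psi$ with $0\le\Psi\le1$,
\begin{equation}\label{g3}
 \int\Psi(X,q,V)\,d\Gamma\ge\int_{t_1}^{t_2}\!\!\int_{\Ns}\Psi\Big(Y,\frac{\nu}{\phi(\nu)},\frac{v}{\phi(\nu)}\Big)\,d\hat\sigma_t\,dt-\Delta .
\end{equation}
\end{proposition}

\begin{proof}
\textit{Step 1: Construction.}
Let $t_0=t_1/2$. For each $k\geq 2$ we make four choices, in this order. The first and third use (L3), and the second uses that $K$ is closed.
\begin{itemize}
\item A smooth cutoff $g$ for $K(t_1)$, supported in $Q$ and equal to $1$ near $K(t_1)$, with $\int\phi(\nabla g)\le p(t_1)+1/k$ and $\int F_{t_2-t_1}g\le|K(t_2)|+k^{-2}$. We also require $F_{t-t_1}g(x)=0$ when $t\le t_2$ and $\dist((x,t),K)\ge1/k$.
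\item A radius $r<\min\{1/k,t_0/2\}$ such that $g(x)=1$ whenever $\dist((x,t_1),K)\le2r$.
\item A smooth cutoff $h$ for $K(t_0)$, supported in $Q$, with $F_{t-t_0}h(x)=0$ when $t\le t_2+1$ and $\dist((x,t),K)\ge r/k$.
\item A $\gamma$-regularization, with $\gamma=1/(k^2|Q|)$, for which Lemma \ref{l:approx} holds for $g$ and $h$ with $T=t_2+1$.
\end{itemize}
The function $u=G_{t-t_0}h$ takes values in $[0,1]$, and in $Q\times[t_0,t_2+1]$ it satisfies
\begin{equation}\label{uprop}
 u\ge1-\gamma\ \text{ on }K,\qquad u\le\gamma\ \text{ where }\dist(\cdot,K)\ge r/k .
\end{equation}
Let $a_k$ be its sup-convolution of radius $r$. By the choice of $r$ we have $a_k(t_1)\le g+\gamma$. Let $b_k$ be given by Proposition \ref{p:obstacle} with datum $g+\gamma$ and $\alpha=1/k$. Since
\[
 u\le a_k\le b_k\le G_{t-t_1}(g+\gamma)\le F_{t-t_1}g+2\gamma ,
\]
the sequence $b_k$ is an outer approximation.

In \eqref{contact}, the first term on the right is at most $k(k^{-2}+3\gamma|Q|)=4/k$. By \eqref{lsc}, $\liminf_k\En_*\ge p(t_2)$. Hence $\limsup_k\iint_{\{b_k>a_k\}}\Phi\le\Delta$.

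Let $S_k$ be the set of points of $Q\times(t_1,t_2)$ at which $a_k$ is differentiable and
\[
 b_k=a_k,\qquad \nabla_{x,t}b_k=\nabla_{x,t}a_k,\qquad \phi(\nabla b_k)\ge(1-1/k)\,\Phi .
\]
The second condition holds a.e.\ on $\{b_k=a_k\}$. By \eqref{reg}, the set where the third fails has energy $O(k\gamma)=O(1/k)$. Therefore
\begin{equation}\label{Sk}
 \limsup_k\iint_{(Q\times(t_1,t_2))\setminus S_k}\Phi\,dx\,dt\le\Delta .
\end{equation}

\smallskip\noindent\textit{Step 2: The normal on the contact set.}
Apply Lemma \ref{l:tubes} to $\pi=\hat\sigma_t\,dt$ restricted to $(t_1,t_2)$. Let $W_k=\{\gamma<b_k<1-\gamma\}$. We claim that
\begin{equation}\label{normals}
 (X,q,V)-\Big(Y,\frac{\nu(Y)}{\phi(\nu(Y))},\frac{v(Y)}{\phi(\nu(Y))}\Big)\longrightarrow0
\end{equation}
as $k\to\infty$, uniformly over the points $X=Y+s\zeta_i\in T_i\cap S_k\cap W_k$.

Take such points $X_k=Y_k+s_k\zeta_i$ along a subsequence, with $Y_k\to Y\in\Ns_i$. Let $X_k'$ maximize $u$ on $\overline B_r(X_k)$. The function $u(\cdot+X'_k-X_k)$ touches $a_k$ from below at $X_k$. Hence $\nabla_{x,t}u(X_k')=\nabla_{x,t}b_k(X_k)$, and this vector is nonzero. It follows that $|X_k'-X_k|=r$ and that $\nabla_{x,t}b_k(X_k)$ is a positive multiple of $X_k'-X_k$.

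Since $\gamma<a_k(X_k)<1-\gamma$, \eqref{uprop} gives
\[
 \dist(X_k,K)\ge r,\qquad \dist(X_k',K)\le r/k .
\]
In particular $s_k\le2r/c$, by Lemma \ref{l:tubes}(ii). After extraction, $(X_k-Y_k)/r\to\bar s\zeta_i$ with $\bar s\ge0$, and $(X_k'-Y_k)/r\to\bar X'$. By Lemma \ref{l:tubes}(i), $(K-Y_k)/r\to K_Y$. So $\bar X'\in K_Y$ and
\[
 |\bar X'-\bar s\zeta_i|=1\le\dist(\bar s\zeta_i,K_Y).
\]
Thus $\bar X'$ is the point of $K_Y$ nearest to $\bar s\zeta_i$. As $\zeta_i\cdot n(Y)>0$, we get $\bar X'-\bar s\zeta_i=-n(Y)$. Therefore the direction of $(\nabla b_k,\pa_tb_k)(X_k)$ converges to that of $(-\nu,v)(Y)$. Since $\Phi/\phi(\nabla b_k)\to1$ on $S_k$, claim \eqref{normals} follows.

\smallskip\noindent\textit{Step 3: Conclusion.}
Let $\Psi_0(Y)$ be the integrand on the right of \eqref{g3}, and extend it as a constant along each segment. By \eqref{Sk} and \eqref{normals},
\[
 \liminf_k\int\Psi\,d\Gamma_k\ge\liminf_k\sum_i\iint_{T_i\cap W_k}\Psi_0\,|\zeta_i\cdot\nabla b_k|\,dx\,dt-\Delta .
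\]
Along each segment, the truncation of $b_k$ to $[\gamma,1-\gamma]$ has variation at least $1-o(1)$, uniformly. By \eqref{area}, the right side is at least $(1-\delta)\int_{\bigcup_i\Ns_i}\Psi_0\,d\pi-\Delta$. Letting $\delta\to0$ proves \eqref{g3}.
\end{proof}

\subsection{Proof of Theorem \ref{A}}

The rectifiability, the formula for the mass and \eqref{bv} were proved in Corollary \ref{c:slices} and Proposition \ref{p:energy}.

\smallskip\noindent\textit{Step 1: Restarting.}
For each $j$ choose finitely many regular times $t^j_0<t^j_1<\cdots$, with $t_0^j<1/j$, the last one larger than $j$, and gaps at most $1/j$. Choose cubes $Q_j\supset K(t^j_0/2)$ that invade $\R^N$. Let $\Gamma^j$ be the sum of the measures given by Proposition \ref{p:key} on the intervals of this partition. Since $p$ is nonincreasing, the errors $\Delta$ add up to at most $P_0/j$. Taking $\eta\equiv1$ in \eqref{g2} and summing, we find $\int\m(q)V^2d\Gamma^j\le P_0$.

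Let $\Gamma$ be a weak-$*$ limit of a subsequence of $\Gamma^j$ on $\R^N\times(0,\infty)\times\mathcal C\times\R$. It satisfies the same quadratic bound. For test functions with compact support in $\R^N\times(0,\infty)$, it satisfies \eqref{g1}, and also \eqref{g2} with left side zero, because the boundary terms telescope.

\smallskip\noindent\textit{Step 2: Identification.}
Let $\Gamma_0$ be the image of $\hat\sigma_t\,dt$ under $Y\mapsto(Y,\nu/\phi(\nu),v/\phi(\nu))$. By \eqref{g3}, the $(X,q,V)$-marginal of $\Gamma$ dominates $\Gamma_0$. By Lemma \ref{l:gamma}, the mass of $\Gamma$ over an open time interval $I\Subset(0,\infty)$ is at most $\int_Ip\,dt$. By Proposition \ref{p:energy}, this is the mass of $\Gamma_0$ over $I$. So the marginal equals $\Gamma_0$.

Return to the fields $\nu,v$ on $\Fl$. We have shown that the $X$-marginal of $\Gamma$ is $\sigma_t\,dt$. Moreover, $\Gamma$-a.e.\ there is a sign $\varsigma=\pm1$ such that
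\begin{equation}\label{signs}
 q=\varsigma\,\frac{\nu}{\phi(\nu)},\qquad \varsigma\zeta\in\pa\phi(\nu),\qquad \varsigma V=\frac v{\m(\nu)} .
\end{equation}
In particular $v\in L^2(\mu_t\,dt)$. Let $\langle\cdot\rangle$ denote the average with respect to the disintegration of $\Gamma$ over $X$, and define
\[
 z=\langle\varsigma\zeta\rangle .
\]
Since $\pa\phi(\nu)$ is closed and convex, $z\in\pa\phi(\nu)$. By \eqref{signs},
\begin{equation}\label{averages}
\begin{aligned}
 \phi(\nu)\langle q\otimes\zeta\rangle&=\nu\otimes z,&\qquad \phi(\nu)\langle Vq\rangle&=\frac{v}{\m(\nu)}\,\nu,\\
 \phi(\nu)\langle\m(q)V\zeta\rangle&=v\,z,&\qquad \phi(\nu)\langle\m(q)V^2\rangle&\ge\frac{v^2}{\m(\nu)} .
\end{aligned}
\end{equation}

\smallskip\noindent\textit{Step 3: The equations.}
Inserting the first line of \eqref{averages} in \eqref{g1} gives \eqref{curv} integrated in time. By separability, \eqref{curv} holds for a.e.\ $t$ and all $\xi$. Inserting the second line in \eqref{g2} gives
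\begin{equation}\label{distr}
 \int_0^\infty\!\!\int\Big(\phi(\nu)\pa_t\eta+v\,z\cdot\nabla\eta-\eta\frac{v^2}{\m(\nu)}\Big)d\mu_t\,dt\ge0
\end{equation}
for all $0\le\eta\in C^1_c(\R^N\times(0,\infty))$. Hence, for $0\le\psi\in C^1_c(\R^N)$, the function
\[
 t\longmapsto\int\psi\,d\sigma_t-\int_0^t\!\int v\,z\cdot\nabla\psi\,d\mu_s\,ds
\]
is essentially nonincreasing. The masses are bounded, so a countable dense family of $\psi$ shows that $\sigma_{t+}$ exists for all $t\ge0$. Now multiply $\eta$ in \eqref{distr} by a function of time that rises from $0$ to $1$ on $[t_1+\delta,t_1+2\delta]$ and returns to $0$ on $[t_2+\delta,t_2+2\delta]$. Letting $\delta\to0$ yields \eqref{brakke}. \qed

\section{Arbitrary initial data and proof of Theorem \ref{B}}\label{s:B}

A set of finite perimeter may be dense, so one cannot simply evolve its closure. Instead we apply an outward force for a short time and let this time tend to zero. The mobility is arbitrary in the next statement.

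\begin{proposition}\label{p:start}
Let $E_0$ have finite measure and finite perimeter. There is an outermost flow $K$ such that $P^+(K(t))\le P^\phi(E_0)$ for all $t>0$, $|K(t)\Delta E_0|\to0$ as $t\downarrow0$, and \eqref{sandwich} holds for every $U_0$ as in Theorem \ref{B}.
\end{proposition}

\begin{proof}
\textit{Step 1: Construction.}
Let $g_k$ be mollifications of $\chi_{E_0\cap B_{R_k}}$. We choose $R_k\to\infty$ and vanishing mollification radii so that $g_k\to\chi_{E_0}$ in $L^1$ and $\int\phi(\nabla g_k)\to P^\phi(E_0)$. Choose cubes $Q_k$ invading $\R^N$ with $\spt g_k\subset\frac12Q_k$. By Lemma \ref{l:approx} and density, there are $(1/k)$-regularizations on $Q_k$ for which $G_tg-F_tg\to0$ uniformly on $Q_k\times[0,1]$, for every $g\in C_c(\R^N)$.

Until Step 2 is complete, all times are rational and lie in $(0,1)$. Let $u_k^\tau$ solve \eqref{pde} with datum $g_k$ and force $\chi_{[0,\tau]}(t)$. Then $0\le u^\tau_k\le1+1/k$. By \eqref{spread} and \eqref{weighted}, for $\tau'<\tau<t$,
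\begin{gather}
 u_k^\tau(x+y,t)\ge u_k^{\tau'}(x,t)\qquad\text{if }\m^o(y)\le\tau-\tau',\label{s1}\\
 \limsup_k\En(u_k^\tau(t))\le e^{C\tau}P^\phi(E_0),\qquad \limsup_k\int_{Q_k}|u_k^\tau(t)-\chi_{E_0}|\le C\sqrt t\,P^\phi(E_0).\label{s2}
\end{gather}
The measures $(g_k+\Phi(\nabla g_k))\,dx$ on $Q_k$ converge narrowly to $\pi_0=\chi_{E_0}dx+\phi(\nu)\Ha^{N-1}\res\pa^*E_0$. So Lemma \ref{l:point} gives, uniformly for $x\in Q_k$ as $k\to\infty$,
\begin{equation}\label{s3}
 u_k^\tau(x,t)\le Ct^{-N/2}\int e^{-|x-y|/\sqrt t}\,d\pi_0(y)+o(1).
\end{equation}

After a diagonal extraction, the hypographs of $u_k^\tau(\cdot,t)$ converge in the Kuratowski sense for all $\tau<t$. The limit is the hypograph of an upper semicontinuous function $w^\tau_t$. This means that $\limsup_ku^\tau_k(x_k,t)\le w_t^\tau(x)$ whenever $x_k\to x$, and that $u^\tau_k(x_k,t)\to w_t^\tau(x)$ for some such sequence. By \eqref{s1}, $w_t^\tau$ is nondecreasing in $\tau$. For $\ell\in(0,1)$ set
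\[
 K^\ell(t)=\bigcap_{\tau<t}\{w_t^\tau\ge\ell\}.
\]
The sets in this intersection are compact by \eqref{s3}. We record two properties.
\begin{itemize}
\item[(a)] For each $\tau$ there is a neighborhood $O$ of $K^\ell(t)$ with $\liminf_k\inf_Ou_k^\tau(t)\ge\ell$.
\item[(b)] For each neighborhood $O$ of $K^\ell(t)$ there is $\ell'\in(0,\ell)$ such that, for all small $\tau$, we have $u_k^\tau(t)<\ell'$ on $Q_k\setminus O$ when $k$ is large.
\end{itemize}
Property (a) follows from \eqref{s1} with $\tau'=\tau/2$, applied along sequences on which $w_t^{\tau'}$ is attained. Property (b) follows from \eqref{s3}, because the compact sets $\{w_t^\tau\ge\ell'\}$ decrease to $K^\ell(t)$ as $\tau\downarrow0$ and $\ell'\uparrow\ell$.

\smallskip\noindent\textit{Step 2: The semigroup property.}
Let $\tau<s<t$. By (a), there is a cutoff $g$ for $K^\ell(s)$ with $u_k^\tau(s)\ge\ell g-o(1)$. Then $w_t^\tau\ge\ell F_{t-s}g$, and so $F_{t-s}(K^\ell(s))\subset K^\ell(t)$.

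Conversely, let $g$ be a cutoff equal to $1$ near $K^\ell(s)$. By (b), $u_k^\tau(s)\le\ell'+g+o(1)$ for small $\tau$. Then $w_t^\tau\le\ell'+F_{t-s}g$, and so $K^\ell(t)\subset\{F_{t-s}g>0\}$. By (L3), $K^\ell(t)=F_{t-s}(K^\ell(s))$. Thus $K^\ell$ extends uniquely to an outermost flow on $(0,\infty)$.

\smallskip\noindent\textit{Step 3: Choice of the level.}
For rational $t\in(0,1)$ set
\[
 e_t(\ell)=\liminf_{j\to\infty}\,\liminf_{k\to\infty}P^\phi\big(\{u_k^{1/j}(t)>\ell\};Q_k\big).
\]
By the coarea formula, Fatou's lemma and \eqref{s2}, $\int_0^1e_t\,d\ell\le P^\phi(E_0)$.

Let $O$ be a neighborhood of $K^\ell(t)$, and take $\ell'$ from (b) for a neighborhood compactly contained in $O$. Let $\ell''\in(\ell',\ell)$. For small $\tau$ and large $k$, the open set $\{u_k^\tau(t)>\ell''\}\cap Q_k$ contains $K^\ell(t)$ and is compactly contained in $O$. Mollifying its indicator gives $P^+(K^\ell(t);O)\le e_t(\ell'')$. Hence $P^+(K^\ell(t))\le e_t(\ell)$ at every Lebesgue point $\ell$ of $e_t$. By \eqref{mono},
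\[
 \sup_{t>0}P^+(K^\ell(t))\le\liminf_{i\to\infty}e_{1/i}(\ell)\qquad\text{for a.e. }\ell .
\]
By Fatou's lemma the right side has integral at most $P^\phi(E_0)$ over $(0,1)$. We can therefore fix $\ell$ for which the left side is at most $P^\phi(E_0)$, and we set $K=K^\ell$.

\smallskip\noindent\textit{Step 4: The initial datum and the inclusions.}
By (a), (b) and \eqref{s2},
\[
 |K(t)\Delta E_0|\le C\big(\ell^{-1}+(1-\ell)^{-1}\big)\sqrt t\,P^\phi(E_0)
\]
for rational $t<1$. By \eqref{mono} this holds for all $t<1$.

Let $U_0$ be as in Theorem \ref{B} and let $\delta>0$. By uniform continuity, $E_0$ contains a ball of fixed radius around each point of $\{U_0\le-\delta\}$. So this set is bounded, and $g_k=1$ on it for large $k$. Let $\theta$ be continuous and nonincreasing, equal to $1$ on $(-\infty,-2\delta]$ and to $0$ on $[-\delta,\infty)$. Comparison gives $w_t^\tau\ge\theta(U(t))$. Hence $\{U(t)<0\}\subset K(t)$ for rational $t<1$, and then for all $t$ by (L1).

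By \eqref{s3} and uniform continuity, $K(s)\subset\{U_0\le\delta\}$ for small rational $s$. By (L1), $K(t)\subset\{U(t-s)\le\delta\}$. Letting $s\to0$ and then $\delta\to0$ completes the proof of \eqref{sandwich}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Theorem \ref{A} applies to the flow of Proposition \ref{p:start}. For regular $t$, the measure $\sigma_t$ dominates the $\phi$-perimeter measure of $K(t)$ and has mass at most $P^\phi(E_0)$. By lower semicontinuity, $\sigma_{0+}$ dominates the $\phi$-perimeter measure of $E_0$. Comparing masses shows that they coincide.

Assume \eqref{nonfat}. Since $K$ is relatively closed, \eqref{sandwich} gives $K=\{U\le0\}$. Fix $s>0$, and apply Proposition \ref{p:start} to the set $K(s)$ and the function $U(s)$. By \eqref{sandwich} and \eqref{nonfat}, the resulting flow is $t\mapsto K(s+t)$. The first part of the proof now identifies $\sigma_{s+}$. It also follows that
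\[
 p(t)\le P^\phi(K(s))\le p(s)\qquad\text{for all }t>s .
\]
So $p(s)=P^\phi(K(s))$ at every continuity point of the monotone function $p$. By Proposition \ref{p:energy}, $\Ha^{N-1}(K(s)^\flat)=0$ for a.e.\ $s$.
\end{proof}

\section{General mobility: proof of Theorem \ref{C}}\label{s:C}

Let $\phi$ be strictly convex and let $\m$ be arbitrary. Sections \ref{s:structure} and \ref{s:B} and Lemma \ref{l:gamma} did not use the natural mobility. It remains to replace Proposition \ref{p:key}.

We repeat Step 1 of the proof of Theorem \ref{A} with free outer approximations. By \eqref{locallsc} and Fatou's lemma, the $X$-marginal of the limit $\Gamma$ dominates $\sigma_t\,dt$. The mass bound then shows that they are equal.

Form the measure \eqref{M} with $\lambda=\sigma_t\,dt$, $R=\langle q\otimes\zeta\rangle$ and $\mathbf b=\langle\m(q)V\zeta\rangle$. By \eqref{g1} and \eqref{g2}, its divergence is a measure. As $\lambda$ is absolutely continuous with respect to $\Ha^N\res\Fl$, \eqref{tangent} gives
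\begin{equation}\label{tang2}
 \langle(\zeta\cdot\nu)\,q\rangle=\nu,\qquad \langle\m(q)V\,\zeta\cdot\nu\rangle=v .
\end{equation}
The vectors $(\zeta\cdot\nu)q$ lie in the ball $\{\phi\le\phi(\nu)\}$, and $\nu$ is an extreme point of this ball. So $(\zeta\cdot\nu)q=\nu$ holds $\Gamma$-a.e. This yields the first two relations in \eqref{signs}. The second identity in \eqref{tang2} then reads $\langle\varsigma V\rangle=v/\m(\nu)$.

Set $z=\langle\varsigma\zeta\rangle$ as before. The first line of \eqref{averages} follows. The last relation in \eqref{averages} follows from Jensen's inequality, and it gives $v\in L^2(\mu_t\,dt)$. If $\phi$ is differentiable, then $\varsigma\zeta=\nabla\phi(\nu)$, and the third relation holds as well. If $\nabla\eta=0$ on $K$, the third relation is not needed. In either case $\sigma_{t+}$ exists, because the flux $\mathbf b$ is locally integrable up to $t=0$. Step 3 of the proof of Theorem \ref{A} and the proof of Theorem \ref{B} now apply unchanged. \qed

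\appendix
\section{The outer perimeter}

\begin{proof}[Proof of Lemma \ref{l:outer}]
Fix an open set $O\supset L$. Let $g_s(x)=|L\cap B_s(x)|/|B_s|$, and set $h_s=\min\{4g_s,1\}$ and $h'_s=\frac43(g_s-\frac14)^+$. Both functions tend to $\chi_L$ in $L^1$ as $s\to0$, and
\[
 \tfrac14\int\phi(\nabla h_s)+\tfrac34\int\phi(\nabla h_s')=\int\phi(\nabla g_s)\le P^\phi(L).
\]
By lower semicontinuity, $\int\phi(\nabla h_s)\to P^\phi(L)$. The function $h_s$ equals $1$ on the open set $\{g_s>1/4\}$. It remains to cover $L\cap\{g_s\le1/4\}$.

For $y\in\pa^*L$ let $H_y$ be the tangent half-space. Let $M_s$ be the set of $y\in\pa^*L$ such that $|(L\Delta H_y)\cap B_{2t}(y)|\le|B_t|/10$ for all $t\le s$. Then $g_s>1/4$ on $M_s$, and $\beta_s:=\Ha^{N-1}(\pa^*L\setminus M_s)\to0$.

Let $x\in L^{(1)}$ satisfy $g_s(x)\le1/4$. Then $g_t(x)=1/2$ for some $t<s$. Suppose that $B_t(x)$ contains a point $y\in M_s$. The volume fraction of $H_y$ in $B_t(x)$ is then within $1/10$ of $1/2$, and so is its fraction in $B_s(x)$. This gives $g_s(x)\ge3/10$, which is false. So the relative isoperimetric inequality yields
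\[
 t^{N-1}\le C\,\Ha^{N-1}\big(B_t(x)\cap\pa^*L\setminus M_s\big).
\]
By Vitali's covering lemma and Federer's theorem, $(L\setminus L^\flat)\cap\{g_s\le1/4\}$ is covered by open balls of radii $r_i\le5s$ with $\sum r_i^{N-1}\le C\beta_s+s$.

Given $\delta>0$, the set $L^\flat$ is covered by finitely many disjoint compact subsets $L_i\subset L^\flat$ of $C^1$ graphs, together with small open balls satisfying $\sum r_i^{N-1}\le\delta$. Suppose that $L_i\subset\{x_N=w(x')\}$ in suitable coordinates. Consider $\psi(x')\,\theta((x_N-w(x'))/\tau)$, where $\psi$ equals $1$ near the projection of $L_i$, and $\theta$ is a unimodal bump equal to $1$ near $0$. This function equals $1$ near $L_i$. Its energy tends to $2\int_{L_i}\phi(\nu)\,d\Ha^{N-1}$ when first $\tau\to0$ and then $\spt\psi$ shrinks to the projection.

Each of the balls has a cutoff of energy at most $Cr_i^{N-1}$. By compactness, finitely many of the open sets on which all these functions equal $1$ cover $L$. The maximum of the corresponding functions is a cutoff for $L$, supported in $O$ when the parameters are small. Its energy is at most
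\[
 \int\phi(\nabla h_s)+2\int_{L^\flat}\phi(\nu)\,d\Ha^{N-1}+C(\beta_s+s+\delta).
\]
Letting $s,\delta\to0$ concludes the proof.
\end{proof}

\end{document}
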